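\documentclass[onecolumn,10pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{construction}{Construction}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathbb{E}}

\title{Optimal Feedback Codes via List Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper is concerned with block codes that correct a fraction $\tau$ of adversarial errors when the sender sees the channel output. Berlekamp and Zigangirov found the best rate of such codes for the binary symmetric channel. For alphabets of size $q\ge3$ with $\tau<1/q$, and for the Z-channel, the problem has remained open. First, we give a scheme in which a list-decodable code controls almost all messages, while the few messages that escape it are separated from one another. Next, we prove a matching upper bound. Together these determine the best rate, for every $\tau$, of every finite channel described by a set of permitted errors. In particular, the Hamming bound is attained for all $q\ge3$ and $\tau\le1/q$, and the best rate for the Z-channel is $(1+\tau)\log_2\frac{2}{1+\tau}+\tau\log_2\tau$. Furthermore, $r$ rounds of feedback suffice to come within $O(\sqrt{\log r/r})$ of the best rate, and for the symmetric channel with full feedback we give a polynomial-time encoder and decoder.
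\end{abstract}

\begin{IEEEkeywords}
Feedback code, list decoding, R\'enyi--Ulam game, Hamming bound, Z-channel, code rate
\end{IEEEkeywords}

\section{Introduction}

A return link lets a sender see what has been received and adapt the rest of the transmission. When errors are chosen by an adversary, this increases both the achievable rate and the fraction of errors that can be corrected. The same problem is known as the R\'enyi--Ulam game, in which an unknown object must be found from answers of which some are lies; see the survey \cite{Pelc}.

The model is as follows. The sender transmits $n$ symbols from an alphabet of size $q$ and learns each output before choosing the next input. An adversary who knows the code and the message may alter at most $\tau n$ symbols. The \emph{channel} specifies which alterations are permitted. In the \emph{symmetric} channel all of them are, and in the \emph{Z-channel} the only permitted error is $1\to0$. The receiver must always recover the message. The largest asymptotic rate $C(\tau)$ is called the \emph{capacity error function}.

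For the binary symmetric channel, $C(\tau)$ was determined by Berlekamp \cite{Ber} and Zigangirov \cite{Zig}. For $q\ge3$, Ahlswede, Deppe and Lebedev \cite{ADL} showed that $C(\tau)=(1-2\tau)\log_q(q-1)$ when $1/q\le\tau\le1/2$. For smaller $\tau$, their rubber method gives a sequence of tangents to the Hamming bound, and so determines $C(\tau)$ at a sequence of isolated points. Lebedev \cite{Leb} generalized that method, but to our knowledge $C(\tau)$ has not been determined on the interval $(0,1/q)$ for any $q\ge3$. For the Z-channel, Deppe, Lebedev, Maringer and Polyanskii \cite{DLMP} gave a scheme of positive rate for all $\tau<1$ and an upper bound that does not meet it. Errors of limited magnitude were studied in \cite{DLM}. For an arbitrary channel, Dumitriu and Spencer \cite{DS} solved the case of a fixed number of errors, and the case $\tau=1$ is Shannon's zero-error feedback capacity \cite{Sha}. Gupta, Guruswami and Zhang \cite{GGZ} showed that a bounded number of feedback rounds suffices to approach the largest correctable fraction of errors in the binary case.

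Our starting point is an idea of Gu, Vorobyev and Miao \cite{GVM} from multimedia fingerprinting. They split identification into two tasks. A list-decoding property, obtained by random coding, reduces the candidates to a short list, and a separability property then distinguishes the members of that list. In their dynamic scheme the two tasks occupy two successive stages. We make the same split, but we run the two tasks side by side in every stage, because an adversary can save errors for a final stage. The main step is to show that separating the listed messages costs the list-decodable code no rate.

Several other ingredients have a history. Exponential weights on messages go back to Horstein \cite{Hor} and Berlekamp \cite{Ber}, and list reduction with feedback to Ahlswede \cite{Ahl}. Sums of the error counts of the leading candidates are used by Berlekamp and by Spencer and Winkler \cite{SW}. The tests in Section~\ref{sec:forb} resemble the confirmation phases of \cite{Bur,YI}. Our upper bound combines Berlekamp's translation argument with Blackwell's approachability method \cite{Bla}.

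In this paper, first, we determine $C(\tau)$ for every channel and every $\tau$. The new part is the lower bound in the case of the nonbinary symmetric channel, and the upper bound in the case of the Z-channel. Next, we show that every rate below $C(\tau)$ is achievable with a number of feedback rounds that does not depend on $n$. The proofs also cover decoders that output $L$ messages, with a restriction on $q$ for the symmetric channel. Finally, we give efficient codes for the symmetric channel.

Section~\ref{sec:pre} contains the definitions and the main theorem, and Section~\ref{sec:alg} describes the scheme. Sections~\ref{sec:sym} and~\ref{sec:forb} prove the lower bounds, and Section~\ref{sec:up} proves the upper bound. The efficient construction is in Section~\ref{sec:con}. Section~\ref{sec:end} lists what remains open.

\section{Preliminaries}\label{sec:pre}

Let $q\ge2$, $Q=\{0,\ldots,q-1\}$ and $[M]=\{1,\ldots,M\}$. Write
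\[
H_q(\tau)=\tau\log_q(q-1)-\tau\log_q\tau-(1-\tau)\log_q(1-\tau).
\]

\subsection{Feedback codes}

\begin{definition}
A \emph{channel} is a set $G$ of pairs $(x,y)\in Q^2$ with $x\ne y$. Put $c(x,x)=0$, put $c(x,y)=1$ if $(x,y)\in G$, and put $c(x,y)=\infty$ otherwise. The output $y$ is \emph{possible} for the input $x$ if $c(x,y)<\infty$. The channel is \emph{symmetric} if every output is possible for every input.
\end{definition}

\begin{definition}
A \emph{feedback code} of length $n$ and size $M$ consists of maps $f_t:[M]\times Q^{t-1}\to Q$ for $t\in[n]$. The \emph{cost} of a message $m$ along $\mathbf y\in Q^n$ is
\[
\sum_{t=1}^n c\big(f_t(m,y_1,\ldots,y_{t-1}),\,y_t\big).
\]
\begin{enumerate}
\item[1)] The code is a \emph{$(\tau,L)$-code} if, along every $\mathbf y$, at most $L$ messages have cost at most $\tau n$.
\item[2)] The code has \emph{$r$ stages} if $[n]$ is split into $r$ fixed consecutive intervals of length at most $\lceil n/r\rceil$, and each $f_t$ depends only on the message and the outputs in earlier intervals.
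\end{enumerate}
\end{definition}

Thus $L=1$ is ordinary error correction, and $r=n$ is unrestricted feedback. We treat $G$ and $L\ge1$ as fixed.

\subsection{Code rate}

Let $M_G(n,\tau;L)$ be the largest size of a $(\tau,L)$-code of length $n$, and put
\[
C_G(\tau;L)=\limsup_{n\to\infty}\frac{\log_qM_G(n,\tau;L)}{n}.
\]
The answer involves two quantities. The first governs list decoding. For $\lambda\ge0$, let
\begin{equation}\label{eq:E}
E(\lambda)=-\ln\,\min_P\max_{y\in Q}\sum_{x\in Q}P(x)e^{-\lambda c(x,y)},
\end{equation}
where $P$ ranges over the distributions on $Q$, and terms with $c(x,y)=\infty$ are zero even when $\lambda=0$. The function $E$ is nondecreasing, and $0\le E\le\ln q$. The second governs separation:
\begin{equation}\label{eq:tauG}
\tau_G=\begin{cases}
\min\big\{\frac{L}{L+1},\frac{q-1}{q+1}\big\}&\text{if $G$ is symmetric},\\
\infty&\text{if some $L+1$ inputs have no common possible output},\\
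1&\text{otherwise}.
\end{cases}
\end{equation}
The $L+1$ inputs need not be distinct.

\begin{example}
Let $L=1$. Then $\tau_G=1/3$ for the binary symmetric channel, $\tau_G=1/2$ for the symmetric channel with $q\ge3$, and $\tau_G=1$ for the Z-channel.
\end{example}

For $\tau\ge0$, define
\begin{equation}\label{eq:F}
F(\tau)=\frac1{\ln q}\,\sup_{\lambda>0}\Big[\min\{E(\lambda),\lambda\tau_G\}-\lambda\tau\Big].
\end{equation}

\begin{theorem}\label{thm:main}
Let $0<\tau\le1$.
\begin{enumerate}
\item[1)] For all $1\le r\le n$ there is an $r$-stage $(\tau,L)$-code of length $n$ and rate at least $F(\tau)-O\big(\sqrt{\ln(2r)/r}\big)$. The implied constant depends only on $q$, $L$ and $\tau$.
\item[2)] If $L=1$, or $G$ is not symmetric, or $q\ge2L+1$, then $C_G(\tau;L)=F(\tau)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item[1)] For the symmetric channel with $q\ge3$,
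\[
C_G(\tau;1)=\begin{cases}1-H_q(\tau)&\text{if }0<\tau\le1/q,\\(1-2\tau)\log_q(q-1)&\text{if }1/q\le\tau\le1/2,\\0&\text{if }\tau\ge1/2.\end{cases}
\]
\item[2)] For the Z-channel and $0<\tau\le1$,
\[
C_G(\tau;1)=(1+\tau)\log_2\frac2{1+\tau}+\tau\log_2\tau.
\]
\end{enumerate}
\end{corollary}

\begin{IEEEproof}
1) For every $P$, the average over $y$ of the sum in \eqref{eq:E} is $(1+(q-1)e^{-\lambda})/q$, and the uniform $P$ makes all these sums equal. Hence
\begin{equation}\label{eq:Esym}
E(\lambda)=\ln\frac{q}{1+(q-1)e^{-\lambda}}.
\end{equation}
For $\lambda>0$ we have $E(\lambda)\le\lambda/2$ exactly when $e^\lambda\ge(q-1)^2$. The concave function $E(\lambda)-\lambda\tau$ has its maximum $(1-H_q(\tau))\ln q$ at $e^\lambda=(q-1)(1-\tau)/\tau$. This point satisfies $e^\lambda\ge(q-1)^2$ exactly when $\tau\le1/q$. For $1/q\le\tau\le1/2$ the supremum in \eqref{eq:F} is therefore attained at $e^\lambda=(q-1)^2$. For $\tau\ge1/2$ it is zero.

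2) The two sums in \eqref{eq:E} are $P(1)$ and $1-P(1)(1-e^{-\lambda})$. Equating them gives $E(\lambda)=\ln(2-e^{-\lambda})\le\lambda$. The supremum is found at $e^{-\lambda}=2\tau/(1+\tau)$.
\end{IEEEproof}

Table~\ref{tab:known} compares these statements with earlier work.

\begin{table}[h]\centering
\caption{The capacity error function for $L=1$}\label{tab:known}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|}\hline
Channel&Earlier work&Theorem~\ref{thm:main}\\\hline
Symmetric, $q=2$&all $\tau$ \cite{Ber,Zig}&same value, with boundedly many stages\\\hline
Symmetric, $q\ge3$&$\tau\ge1/q$ and isolated $\tau<1/q$ \cite{ADL}&all $\tau$\\\hline
Z-channel&lower and upper bounds \cite{DLMP}&the lower bound is exact\\\hline
Arbitrary&fixed number of errors \cite{DS}; $\tau=1$ \cite{Sha}&all $\tau$\\\hline
\end{tabular}
\end{table}

\section{A coding scheme with list decoding}\label{sec:alg}

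Call $(a,\lambda)$ \emph{admissible} if $\lambda>0$ and $0\le a\le\min\{E(\lambda),\lambda\tau_G\}$. Fix an admissible pair, and put
\[
\ell=\lceil n/r\rceil,\qquad\Delta(x,y)=a-\lambda c(x,y)\in[-\infty,a].
\]
Every message $m$ has a \emph{score} $u_m$. The score starts at $-\ln M$ and changes by $\Delta(x,y)$ whenever $m$ would send $x$ and the output is $y$. Both parties can compute all scores from the outputs.

\begin{lemma}\label{lem:score}
Suppose that, along every $\mathbf y$, at most $L$ messages end with score greater than $U$. If $\ln M<(a-\lambda\tau)n-U$, then the code is a $(\tau,L)$-code.
\end{lemma}

\begin{IEEEproof}
A message of cost at most $\tau n$ ends with score at least $(a-\lambda\tau)n-\ln M>U$.
\end{IEEEproof}

Our goal is therefore to keep all but $L$ scores small. We maintain an ordered list $\W$ of exceptional messages, and a \emph{level} $v$ that bounds the scores of the other messages.

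\begin{definition}
A \emph{plan} is a distribution $P$ on $Q$ together with a function $d:Q\to\mathbb R$ such that
\begin{equation}\label{eq:plan}
\sum_xP(x)e^{\Delta(x,y)}\le e^{d(y)}\qquad\text{for all }y\in Q.
\end{equation}
\end{definition}

The scheme is Algorithm~\ref{alg}. It has two components. The \emph{rule} is a function of the current list, scores and level. It chooses the symbols of the listed messages and a plan. The \emph{filter} chooses the words of the unlisted messages and decides which of them join the list. Every choice depends only on outputs already fed back, so the result is an $r$-stage code.

\begin{algorithm}[h]
\caption{Separating and filtering}\label{alg}
\textbf{Input:} a rule and a filter\\
\textbf{Output:} the messages of cost at most $\tau n$
\begin{algorithmic}[1]
\State $\W=\emptyset$, $v=0$.
\For{each of the $r$ stages}
\State The rule chooses a plan $(P,d)$ and a symbol $x_m$ for every $m\in\W$. \Comment{Step 1}
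\State Each $m\in\W$ is assigned the word that repeats $x_m$ throughout the stage.
\State The filter assigns a word to every $m\notin\W$. \Comment{Step 2}
\State The sender transmits the word of its message, and the outputs $y_t$ are fed back.
\State The scores are updated, and $\sum_td(y_t)$ is added to $v$.
\State The filter appends some messages to $\W$.
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{definition}
A filter is an \emph{$(N,T)$-filter} for a given rule if the following hold along every $\mathbf y$:
\begin{enumerate}
\item[1)] $|\W|\le N$ at all times;
\item[2)] initially and after every stage, $u_m\le v+T$ for all $m\notin\W$.
\end{enumerate}
\end{definition}

The next theorem plays the role of the random coding bound for list decoding in \cite{GVM}. The point to note is that the plans may depend on the earlier random choices.

\begin{theorem}\label{thm:filter}
For every $M$ and every rule there is an $(N,T)$-filter with $T=n/\sqrt r$ and $N=\lceil\sqrt r\ln q\rceil$.
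\end{theorem}

\begin{IEEEproof}
We construct the filter at random, stage by stage. For every sequence of outputs of the earlier stages, the choices already made determine a plan $(P,d)$. Give each unlisted message a word whose letters are drawn independently from $P$. After the stage, list every unlisted message with $u_m>v+T$. Condition 2) then holds by construction.

Fix $\mathbf y$. Let $Z_m(i)$ be the value of $Me^{u_m-v}$ after stage $i$, frozen from the moment when $m$ is listed. Then $Z_m(0)=1$. Given the choices made in the first $i-1$ stages, the variables $Z_m(i)$, $m\in[M]$, are independent, and by \eqref{eq:plan} their expectations are at most $Z_m(i-1)$. Consequently $\E\prod_{m\in S}Z_m(r)\le1$ for every $S\subseteq[M]$.

A listed message has $Z_m(r)>Me^T$. By Markov's inequality, all members of $S$ are listed with probability at most $(Me^T)^{-|S|}$. So the probability that more than $N$ messages are listed along some $\mathbf y$ is at most
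\[
q^n\binom{M}{N+1}(Me^T)^{-(N+1)}\le q^ne^{-T(N+1)}<1.
\]
Hence some outcome also satisfies condition 1).
\end{IEEEproof}

\section{Lower bound for the symmetric channel}\label{sec:sym}

Throughout this section $G$ is symmetric. Put
\[
b=\lambda-a,\qquad\alpha=1-\tau_G=\max\Big\{\frac1{L+1},\frac2{q+1}\Big\}.
\]
Then $\Delta(x,y)$ equals $a$ if $x=y$ and $-b$ otherwise. By \eqref{eq:Esym}, admissibility says that
\begin{equation}\label{eq:adm}
e^a+(q-1)e^{-b}\le q\qquad\text{and}\qquad b\ge\alpha\lambda.
\end{equation}
Every distribution $P$ forms a plan with the function
\begin{equation}\label{eq:dP}
d_P(y)=\ln\big(e^{-b}+(e^a-e^{-b})P(y)\big)\in[-b,a].
\end{equation}

The following lemma is the key step. It says that a weighted average of the level and the listed scores can be prevented from rising, as long as no listed message has too much of the weight. Roughly, the unlisted messages are steered away from the symbols that the listed messages use.

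\begin{lemma}\label{lem:bal}
Let $\gamma_0>0$ and $0\le\gamma_m\le1/(L+1)$ for $m\in\W$, with $\gamma_0+\sum_{m\in\W}\gamma_m=1$. There are symbols $x_m$ and a distribution $P$ such that
\begin{equation}\label{eq:drift}
\gamma_0d_P(y)+\sum_{m\in\W}\gamma_m\Delta(x_m,y)\le0\qquad\text{for all }y\in Q.
\end{equation}
\end{lemma}

\begin{IEEEproof}
Start with each $m\in\W$ in a group of its own. While there are more than $q$ groups, merge the two lightest. Each merged group has weight at most $2/(q+1)$. We end with at most $q$ groups, each of weight at most $\alpha$. Give different groups different symbols, and let $\Gamma_y\le\alpha$ be the weight with symbol $y$.

The sum in \eqref{eq:drift} equals $\lambda\Gamma_y-b(1-\gamma_0)$. So we need $d_P(y)\le g(y)$, where
\[
g(y)=\frac{b(1-\gamma_0)-\lambda\Gamma_y}{\gamma_0}.
\]
Since $\lambda\Gamma_y\le\alpha\lambda\le b$, we have $g(y)\ge-b$. Since $\sum_y\Gamma_y=1-\gamma_0$ and $b\ge\alpha\lambda\ge\lambda/q$, the average of $g$ is
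\[
\frac{(1-\gamma_0)(b-\lambda/q)}{\gamma_0}\ge0.
\]
Jensen's inequality and \eqref{eq:adm} now give $\sum_ye^{g(y)}\ge q\ge e^a+(q-1)e^{-b}$. Therefore the numbers
\[
p_y=\frac{e^{g(y)}-e^{-b}}{e^a-e^{-b}}
\]
are nonnegative and have sum at least $1$. Let $P(y)=p_y/\sum_xp_x$. Then $P(y)\le p_y$, which gives $d_P(y)\le g(y)$.
\end{IEEEproof}

\begin{theorem}\label{thm:sym}
Let $N\ge1$ and $T\ge0$. There is a rule such that, with any $(N,T)$-filter for it, at most $L$ messages end with score greater than
\[
U=T+\lambda\ell+\Big(1+\frac{(L+1)\lambda^2}{8}\Big)\ell\sqrt{r(1+\ln N)}.
\]
\end{theorem}

\begin{IEEEproof}
Put $\theta=\ell^{-1}\sqrt{(1+\ln N)/r}$, and define
\[
z_0=e^{\theta(v+T+\lambda\ell)},\qquad z_m=\frac{e^{\theta u_m}}{N}\quad(m\in\W),\qquad
\Psi=\sum_{\substack{S\subseteq\W\\|S|\le L+1}}z_0^{\,L+1-|S|}\prod_{m\in S}z_m.
\]
At the start of a stage, let $S$ be a random subset, chosen with probability proportional to its term in $\Psi$. Set
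\[
\gamma_m=\frac{\Pr(m\in S)}{L+1},\qquad\gamma_0=\frac{\E[L+1-|S|]}{L+1}.
\]
These weights satisfy the hypotheses of Lemma~\ref{lem:bal}; in particular $\gamma_0>0$ because $\Pr(S=\emptyset)>0$. The rule uses the symbols $x_m$ and the plan $(P,d_P)$ from that lemma. The potential $\Psi$ changes in two ways.

(i) \emph{Transmission.} Suppose that the stage has length $\ell'\le\ell$, and that it changes $v$ by $\delta_0$ and $u_m$ by $\delta_m$. All these changes lie in $[-b\ell',a\ell']$. The term indexed by $S$ is multiplied by $e^{\theta X}$, where
\[
X=(L+1-|S|)\delta_0+\sum_{m\in S}\delta_m.
\]
The variable $X$ lies in an interval of length at most $(L+1)\lambda\ell$. Summing \eqref{eq:drift} over the outputs of the stage gives
\[
\E X=(L+1)\Big(\gamma_0\delta_0+\sum_{m\in\W}\gamma_m\delta_m\Big)\le0.
\]
Hoeffding's lemma \cite{Hoe} states that $\E e^{\theta X}\le\exp(\theta\,\E X+\theta^2w^2/8)$ if $X$ lies in an interval of length $w$. So $\Psi$ is multiplied by at most $\exp(\theta^2(L+1)^2\lambda^2\ell^2/8)$.

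(ii) \emph{Listing.} A message $m$ that is listed after the stage had $u_m\le v+T$ before it. During the stage $u_m-v$ rose by at most $\lambda\ell$, so now $z_m\le z_0/N$. Each new term, indexed by $S\cup\{m\}$, is at most $1/N$ times the existing term indexed by $S$. Thus listing $m$ multiplies $\Psi$ by at most $1+1/N$. This happens at most $N$ times in total.

Initially $\Psi=e^{(L+1)\theta(T+\lambda\ell)}$. By (i) and (ii), at the end
\begin{equation}\label{eq:psi}
\ln\Psi\le(L+1)\theta(T+\lambda\ell)+\frac{r\theta^2(L+1)^2\lambda^2\ell^2}{8}+1.
\end{equation}
Suppose that $L+1$ messages end with score at least $u$, and let $S$ consist of those that are listed. Each unlisted one satisfies $e^{\theta u_m}\le z_0$. So the term indexed by $S$ is at least $(e^{\theta u}/N)^{L+1}$. Comparing with \eqref{eq:psi} gives
\[
u\le T+\lambda\ell+\frac{1+\ln N}{\theta}+\frac{r\theta(L+1)\lambda^2\ell^2}{8}=U,
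\]
which proves the theorem.
\end{IEEEproof}

\section{Lower bound for the other channels}\label{sec:forb}

When some error is forbidden, listed messages can be tested directly.

\begin{theorem}\label{thm:forb}
Let $G$ be a channel that is not symmetric. There is a rule such that, with any $(N,T)$-filter for it, at most $L$ messages end with score greater than $U=T+(N+1)a\ell$.
\end{theorem}

\begin{IEEEproof}
We first choose inputs $s_0,s_1,\ldots,s_L$ such that
\begin{equation}\label{eq:test}
\Delta(s_0,y)\le0\quad\text{whenever $y$ is possible for all of }s_1,\ldots,s_L.
\end{equation}
If $\tau_G=\infty$, take inputs with no common possible output; then $\Delta(s_0,y)=-\infty$. If $\tau_G=1$, take $s_0,s_1$ with $c(s_1,s_0)=\infty$, and put $s_2=\cdots=s_L=s_1$. An output $y$ that is possible for $s_1$ differs from $s_0$, so $\Delta(s_0,y)\le a-\lambda\le0$.

Call a message \emph{live} if its score is finite. The first $L$ live messages of $\W$, or all of them if there are fewer, are the \emph{leaders}. New messages join at the end of $\W$, so a leader remains a leader as long as it is live. The rule has two cases.

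\textbf{Case 1.} There are fewer than $L$ leaders. Take $P$ optimal in \eqref{eq:E} and $d=0$. This is a plan because $a\le E(\lambda)$. Listed messages send arbitrary symbols.

\textbf{Case 2.} There are $L$ leaders. They send $s_1,\ldots,s_L$, the other listed messages send $s_0$, and $P$ is concentrated on $s_0$. Put $d(y)=0$ if $y$ is possible for all of $s_1,\ldots,s_L$, and $d(y)=a$ otherwise. This is a plan by \eqref{eq:test}. Call the stage \emph{fatal} if some output is impossible for one of $s_1,\ldots,s_L$.

A leader dies in every fatal stage, so there are at most $N$ fatal stages. We claim that, after $k$ fatal stages, $v\le ka\ell$ and every message other than the leaders has score at most $T+(k+1)a\ell$.

The bound on $v$ holds because $v$ changes only in fatal stages. An unlisted message has score at most $v+T$. A newly listed message exceeds the previous value of $v+T$ by at most $a\ell$. Finally, while a live listed message is not a leader, we are in Case 2. By \eqref{eq:test}, its score can then rise only in a fatal stage, and by at most $a\ell$. This proves the claim, and the theorem follows with $k\le N$.
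\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}, part 1)]
The expression in \eqref{eq:F} is negative for $\lambda>(\ln q)/\tau$, while $F(\tau)\ge0$. So there is an admissible pair with $\lambda\le(\ln q)/\tau$ and $a-\lambda\tau\ge F(\tau)\ln q-1/n$. Combine the filter of Theorem~\ref{thm:filter} with the rule of Theorem~\ref{thm:sym} or Theorem~\ref{thm:forb}. Since $\ell\le2n/r$, both rules give $U=O(n\sqrt{\ln(2r)/r})$, independently of $M$. Now apply Lemma~\ref{lem:score}, or take $M=1$ if the claimed rate is not positive.
\end{IEEEproof}

\section{Upper bound}\label{sec:up}

\subsection{The adversary's strategy}

We assume here that $L=1$, or $G$ is not symmetric, or $q\ge2L+1$. The adversary first keeps exponentially many messages alive. When these run out, it concentrates on a few. The following lemma handles the second phase; for the symmetric channel and $L=1$ it is the standard argument \cite{Ber,ADL}.

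\begin{lemma}\label{lem:end}
Let $\tau_G<\infty$. Given $L+2$ messages and $t$ remaining symbols, the outputs can be chosen so that $L+1$ of these messages each incur additional cost at most $\tau_Gt+1$.
\end{lemma}

\begin{IEEEproof}
If $\tau_G=1$, fix $L+1$ messages and always choose an output that is possible for all their inputs. If $G$ is symmetric and $q\ge2L+1$, then $\tau_G=L/(L+1)$. Fix $L+1$ messages and output their symbols in rotation. Each pays at most $t-\lfloor t/(L+1)\rfloor$.

The remaining case is the binary symmetric channel with $L=1$. Assume $t\ge1$ and put $k=\lceil t/3\rceil$. Output the majority symbol of the three messages, so that at most one of them pays at each step. If one has paid $k$, discard it. From then on, output the symbol of whichever remaining message has paid more, breaking ties arbitrarily. These two pay at most $t-k\le2k$ in total. One of them could reach $k+1$ only if both had already paid $k$, which would make the total $2k+1$. So each pays at most $k$.
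\end{IEEEproof}

\begin{theorem}\label{thm:up}
For $0<\tau\le1$ we have $C_G(\tau;L)\le F(\tau)$.
\end{theorem}

\begin{IEEEproof}
Fix $0<\sigma<\min\{\tau,\tau_G\}$ and $R>\rho>F(\sigma)\ln q$. We show that, for large $n$, no code of size $M\ge e^{Rn}$ is a $(\tau,L)$-code. This gives $C_G(\tau;L)\le F(\sigma)$. The function $F$ is finite and convex on $[0,\infty)$, hence continuous on $(0,\infty)$, and it vanishes at arguments that are at least $\tau_G$. So the theorem follows by letting $\sigma$ increase to $\min\{\tau,\tau_G\}$.

Put $\lambda_0=\rho/(\tau_G-\sigma)$, which is zero if $\tau_G=\infty$. For positive $\lambda\ge\lambda_0$ we have $\min\{E(\lambda),\lambda\tau_G\}<\rho+\lambda\sigma\le\lambda\tau_G$. Therefore
\begin{equation}\label{eq:half}
E(\lambda)\le\rho+\lambda\sigma\qquad\text{for all }\lambda\ge\lambda_0,
\end{equation}
where the case $\lambda=0$ follows from the monotonicity of $E$.

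\textbf{Phase 1.} Let $h=\lceil n^{1/4}\rceil$ and $\mu=n^{-1/2}$. The adversary works in blocks of $h$ symbols. At a block boundary $t$ it holds a set $S$ of messages that all have the same cost $s$ so far. Initially $S=[M]$. Write
\[
k=\ln\frac M{|S|},\qquad A=s-\sigma t,\qquad B=k-\rho t+\lambda_0A,\qquad A_+=\max\{A,0\}.
\]
For the next block it sets $\lambda=\lambda_0+\mu A_+$. It gives each $m\in S$ the weight $e^{-\lambda j}$, where $j$ is the cost incurred by $m$ so far within the block; the weight is zero if $j=\infty$.

Apply \eqref{eq:E} to the weighted distribution of the next input. Some output multiplies the total weight by at least $e^{-E(\lambda)}$, and the adversary chooses such an output at every step. After the block, some value $j\in\{0,\ldots,h\}$ accounts for weight at least $|S|e^{-E(\lambda)h}/(h+1)$. The adversary keeps only the messages with this $j$. Writing $\delta$ for the change over the block, we obtain
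\begin{equation}\label{eq:block}
\delta k+\lambda j\le E(\lambda)h+\ln(h+1).
\end{equation}
Since $\delta A=j-\sigma h$, inequalities \eqref{eq:half} and \eqref{eq:block} give
\[
\delta B+\mu A_+\,\delta A\le\ln(h+1).
\]
Also $(A+\delta A)_+^2\le A_+^2+2A_+\,\delta A+h^2$. Summing over the blocks, we find that at every boundary
\[
B+\frac\mu2A_+^2\le\frac nh\Big(\ln(h+1)+\frac{\mu h^2}2\Big)=O(n^{3/4}\ln n).
\]
As $B\ge-(\rho+\lambda_0)n$, it follows that
\begin{equation}\label{eq:AB}
B\le o(n)\qquad\text{and}\qquad A\le O(n^{3/4}),
\end{equation}
uniformly over all codes.

Phase 1 stops at the first boundary with $t>n-h$ or $k>\rho n$. By \eqref{eq:block}, one block increases $k$ by at most $h\ln q+\ln(h+1)$. So at the stopping time $|S|\ge e^{(R-\rho)n-o(n)}$. Moreover, if $k>\rho n$, then \eqref{eq:AB} gives
\begin{equation}\label{eq:stop}
\rho(n-t)+\lambda_0A\le o(n).
\end{equation}

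\textbf{Phase 2.} Suppose first that $t>n-h$ or $\tau_G=\infty$. Then $n-t=o(n)$; in the second case this follows from \eqref{eq:stop}. At each remaining step, output the most popular symbol in $S$ and discard the messages that disagree. At least $|S|q^{-(n-t)}>L$ messages remain. Their cost is $s\le\sigma n+o(n)<\tau n$.

Otherwise $k>\rho n$ and $\lambda_0>0$. Dividing \eqref{eq:stop} by $\lambda_0$ gives $A\le-(\tau_G-\sigma)(n-t)+o(n)$, that is,
\[
s+\tau_G(n-t)\le\sigma n+o(n).
\]
By Lemma~\ref{lem:end}, the adversary can finish with $L+1$ messages of cost less than $\tau n$. In both cases the code is not a $(\tau,L)$-code.
\end{IEEEproof}

Theorem~\ref{thm:up}, together with part 1) of Theorem~\ref{thm:main} for $r=n$, proves part 2).

\subsection{Remarks}

For $q=2$ and $L=1$, the condition $E(\lambda)\le\lambda/3$ reads $e^{\lambda/3}\ge(1+\sqrt5)/2$, and \eqref{eq:F} is the Berlekamp--Zigangirov curve. For $\tau=1$ and $L=1$, it equals $E(0)/\ln q$ if two inputs have no common output and zero otherwise, which is Shannon's formula.

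The rubber method of \cite{ADL} achieves the rates $(1-(j+1)\tau)\log_q\zeta_j$ for $j=1,2,\ldots$, where $\zeta_j>1$ solves $\zeta^{j+1}=q\zeta^j-q+1$. These correspond to the admissible pairs with $a=E(\lambda)$ for which $\lambda/a$ is an integer. Theorem~\ref{thm:sym} removes this integrality restriction. Table~\ref{tab:num} shows the difference for $q=3$.

\begin{table}[h]\centering
\caption{Rates for the ternary symmetric channel}\label{tab:num}
\begin{tabular}{|c|c|c|c|c|c|c|}\hline
$\tau$&0.05&0.10&0.15&0.20&0.25&0.30\\\hline
Rubber method&0.7802&0.6404&0.5032&0.3786&0.3155&0.2524\\\hline
$C_G(\tau;1)$&0.7878&0.6410&0.5206&0.4183&0.3304&0.2547\\\hline
\end{tabular}
\end{table}

\section{A construction with efficient decoding}\label{sec:con}

The bound in Theorem~\ref{thm:sym} depends only logarithmically on $N$. We can therefore afford a much longer list, and this permits a deterministic filter based on Horstein's cutting of an interval \cite{Hor}.

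\begin{construction}\label{con}
Let $G$ be symmetric and $r=n$. Given a plan $(P,d)$, represent the unlisted messages, in increasing order, by consecutive segments of lengths $e^{u_m}$. Let $W$ be their total length. Cut the resulting interval into $q$ consecutive pieces of lengths $P(x)W$. A message whose segment lies inside piece $x$ sends $x$. A message whose segment has a cut point in its interior sends $0$ and is listed after this step.
\end{construction}

\begin{lemma}\label{lem:det}
Construction~\ref{con} is a $((q-1)n,0)$-filter for every rule.
\end{lemma}

\begin{IEEEproof}
Each step lists at most $q-1$ messages. After output $y$, the messages that remain unlisted have total length at most $W\sum_xP(x)e^{\Delta(x,y)}\le We^{d(y)}$. Initially $W=1$, so $W\le e^v$ at all times. In particular, $u_m\le v$ for every unlisted $m$.
\end{IEEEproof}

\begin{theorem}
Let $G$ be symmetric and $0<R<F(\tau)$. For all large $n$ there is a $(\tau,L)$-code of length $n$ and rate at least $R$ whose encoder and decoder are deterministic and run in time polynomial in $n$.
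\end{theorem}

\begin{IEEEproof}
Choose an admissible pair with $a-\lambda\tau>R\ln q$. Slightly decreasing $a$ and increasing $b$ preserves this inequality and \eqref{eq:adm}. So we may assume that $e^a$ and $e^{-b}$ are rational. Take $M=\lceil q^{Rn}\rceil$. By Lemma~\ref{lem:det}, Theorem~\ref{thm:sym} applies with $\ell=1$, $T=0$ and $N=(q-1)n$. It gives $U=O(\sqrt{n\ln n})$, so Lemma~\ref{lem:score} applies for large $n$. It remains to implement the rule and the filter.

(i) \emph{The rule.} The potential $\Psi$ has polynomially many terms, all positive. We can therefore compute rational numbers $\hat\gamma_m\ge0$ with $\gamma_m-1/(nN)\le\hat\gamma_m\le\gamma_m$. Put $\hat\gamma_0=1-\sum_m\hat\gamma_m$, and choose the symbols $x_m$ by applying the merging procedure of Lemma~\ref{lem:bal} to these weights.

By that lemma, some $P$ satisfies \eqref{eq:drift} for $\hat\gamma$. The function $d_P$ is Lipschitz in $P$. Hence an exhaustive search over the $O(n^{q-1})$ distributions with denominator $n$ finds one that satisfies \eqref{eq:drift} for $\gamma$, with $O(1/n)$ in place of zero. This adds $O(\theta)$ to the right side of \eqref{eq:psi}, and thus only $O(1)$ to $U$.

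(ii) \emph{The filter.} Store the unlisted messages as runs of consecutive integers of equal cost. Each step splits runs only at the $q-1$ cut points, so there are always $O(n)$ runs. All lengths are rational numbers with $O(n)$ bits, and the cut points can be located exactly.

Both parties maintain this state. The encoder looks up its message in the list or in a run. At the end, the decoder outputs the listed messages and the runs of cost at most $\tau n$, which together contain at most $L$ messages.
\end{IEEEproof}

\section{Conclusion}\label{sec:end}

We determined the capacity error function with feedback for every finite channel given by a set of permitted errors. The codes combine list decoding with separation of the listed messages, and a bounded number of stages brings them arbitrarily close to the optimum.

Three questions remain. First, for the symmetric channel with $L\ge2$ and $q\le2L$ we have only a lower bound. It is not tight in general: for $q=L=2$ it vanishes at $\tau=1/3$, whereas Gupta and Zhang \cite{GZ} show that any error fraction below $3/7$ can be list decoded. Second, our codes with a bounded number of stages are obtained by random coding, and efficient versions would be desirable. Third, we do not know the answer when different errors have different finite costs.

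\end{document}
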